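\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The Yang--Mills heat flow with critical Gaussian initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

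\begin{abstract}
We study the Yang--Mills heat flow in the DeTurck gauge with Gaussian initial data of scaling-critical regularity. Local solutions exist when the covariance is as singular as $|x|^{-2}(\log\frac1{|x|})^{-\gamma}$ with $\gamma>1$, and this range of $\gamma$ is optimal. For the 4D Gaussian free field, truncated at frequency $N$ and multiplied by $\lambda/\sqrt{\log N}$, there is a sharp transition at a value $\lambda_c\in(0,\infty)$. Below $\lambda_c$ the rescaled flow converges to an explicitly renormalized Gaussian field. Above $\lambda_c$ its scale-invariant norm diverges. Without the logarithmic factor, the flow blows up in time $O(N^{-2})$ with probability tending to one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge3$ and a compact group $G$ of unitary matrices. Give its Lie algebra $\g$ the inner product $\langle S,S'\rangle=-\operatorname{Tr}(SS')$, and let $(S^a)$ be an orthonormal basis. In the DeTurck gauge, the Yang--Mills heat flow of a connection $A:\T^d\to\g^d$ is
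\begin{equation}\label{ZDDS}\tag{ZDDS}
\partial_tA_i=\Delta A_i+\sum_{j=1}^d\big[A_j,\,2\partial_jA_i-\partial_iA_j+[A_j,A_i]\big],\qquad1\le i\le d.
\end{equation}
The equation is invariant under $A\mapsto\ell A(\ell^2t,\ell x)$. Random initial data are therefore critical when their covariance behaves like $|x|^{-2}$, as it does for the Gaussian free field (GFF) in four dimensions.

Cao and Chatterjee \cite{CC} solved \eqref{ZDDS} locally in time for a class of random data with covariance $O(|x|^{-\beta})$, $\beta<\min\{4/3,d/2\}$. This class contains the 3D GFF, which was also treated by Chandra, Chevyrev, Hairer and Shen \cite{CCHS}. Chevyrev and Mirsajjadi reached the whole subcritical range $\beta<2$, first for Gaussian fields \cite{CM1} and then for fields with a spectral gap inequality \cite{CM2}. These proofs subtract finitely many Picard iterates, and the number needed diverges as $\beta\uparrow2$.

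At criticality, the closest results concern scalar equations in two dimensions with logarithmically attenuated white noise data. They are due to Gabriel, Rosati and Zygouras \cite{GRZ} for the Allen--Cahn equation, and to Castillo and Dunlap \cite{CD} for more general reaction terms. Those equations obey a comparison principle and have no derivative in the nonlinearity. This paper treats the critical case of \eqref{ZDDS}.

\subsection{The main results}

The first theorem does not use the Lie bracket. Let $\mathsf E$ be a Euclidean space, and consider
\begin{equation}\label{NLH}
\partial_tA=\Delta A+\cN(A),\qquad\cN(A)=B(A,\nabla A)+P(A,A,A).
\end{equation}
Here $B(u,\nabla v)=\sum_jB_j(u,\partial_jv)$, each $B_j:\mathsf E^2\to\mathsf E$ is bilinear, and $P:\mathsf E^3\to\mathsf E$ is symmetric and trilinear. We regard distributions on $\T^d=\R^d/\mathbb Z^d$ as periodic distributions on $\R^d$, and write $e_n(x)=e^{2\pi\mathrm in\cdot x}$. Our assumptions on a random $\mathsf E$-valued distribution $X$ are the following.
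\begin{enumerate}[label=(\Alph*)]
\item\label{A} $X$ is centered, Gaussian and stationary, and $X(-\,\cdot)$ has the same law as $X$.
\item\label{B} There are $\kappa\in(0,1/4]$ and a nondecreasing $g:(0,1]\to(0,\infty)$ with this property. If $t\le1$, $|y|\le\sqrt t$, and $\phi\in C_c^\infty(\R^d,\mathsf E)$ is supported in a ball of radius $\sqrt t$ with $\|\phi\|_2=1$, then
\[
\E(X,\phi)^2\le g(t)^2t^{d/2-1},\qquad\E\big(X(\cdot+y)-X,\phi\big)^2\le(|y|^2/t)^{2\kappa}g(t)^2t^{d/2-1}.
\]
\item\label{C} $\int_0^1g(t)^2\,dt/t<\infty$.
\end{enumerate}
For example, \ref{B} and \ref{C} hold if the covariance function $\rho$ satisfies
\begin{equation}\label{cov}
|\rho(x)|+|x||\nabla\rho(x)|\le C|x|^{-2}\big(\log(2+1/|x|)\big)^{-\gamma}\quad\text{for some }\gamma>1.
\end{equation}
Let $X_N=\sum_{|n|_\infty\le N}\hat X(n)e_n$ denote the Fourier truncation of $X$.

\begin{theorem}\label{thm:main}
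Assume \ref{A}--\ref{C}, and let $A_N$ be the maximal smooth solution of \eqref{NLH} with $A_N(0)=X_N$. There are random times $T_N,T\in(0,1]$ and a random smooth solution $A$ of \eqref{NLH} on $(0,T)$ such that $A_N$ exists on $[0,T_N]$ and the following hold for all $p\ge1$, $k\ge0$ and $\eta\in(0,1)$:
\[
\sup_N\E T_N^{-p}+\E T^{-p}<\infty,\qquad\E|T_N^{-1}-T^{-1}|^p\to0,
\]
\[
\E\Big[\sup_{0<t<(1-\eta)T}t^{p(k+1)/2}\big\|1_{\{t<T_N\}}A_N(t)-A(t)\big\|_{C^k}^p\Big]\to0.
\]
Moreover, $(A(t),\phi)\to(X,\phi)$ in probability as $t\downarrow0$, for every test function $\phi$.
\end{theorem}

For the next two theorems the equation is \eqref{ZDDS}, the algebra $\g$ is nonabelian, and $T_N^*$ is the lifespan of $A_N$. For $\gamma\ge0$, let $\Xi^\gamma$ be the $\g^d$-valued field whose real components are independent copies of
\[
\sum_{n\ne0}\frac{\xi_n\,e_n}{|n|^{d/2-1}(\log(2+|n|))^{\gamma/2}}.
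\]
The $\xi_n$ are standard complex Gaussians, independent except that $\xi_{-n}=\overline{\xi_n}$. When $d=4$, the field $\Xi=\Xi^0$ is the GFF, normalized as in \cite{CC}.

\begin{theorem}\label{thm:log}
Let $X=\mu\,\Xi^\gamma$ with $\mu>0$. The conclusion of Theorem \ref{thm:main} holds if and only if $\gamma>1$. If $\gamma<1$, there is a constant $C$ such that $\p(T_N^*\le CN^{-2})\to1$.
\end{theorem}

In particular, local existence fails for every nonzero multiple of the 4D GFF. We therefore let the multiple depend on $N$. Define $R_c$ as the supremum of those $R$ for which $\sqrt t\,\|a(t)\|_\infty$ is bounded, uniformly over all maximal solutions $a$ of \eqref{ZDDS} on $\R^4$ with Schwartz data satisfying $\|\nabla a(0)\|_2\le R$, and over all $t$ in their lifespans. Put
\[
\lambda_c=\frac{R_c}{4\sqrt2\,\pi},\qquad\cC v=-\sum_a[S^a,[S^a,v]].
\]
The Casimir operator $\cC$ is nonnegative, and it acts on $\g^d$ componentwise.

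\begin{theorem}\label{thm:gff}
Let $d=4$ and $A_N(0)=\e_N\Xi_N$, where $\e_N>0$ is bounded and $\e_N\sqrt{\log N}\to\lambda\in[0,\infty]$. Let $S_N=\sup_{t\le1}\sqrt t\,\|A_N(t)\|_\infty$, with $S_N=\infty$ if $T_N^*\le1$. Then $0<\lambda_c<\infty$, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\lambda<\lambda_c$, then $\p(S_N\le M)\to1$ for some constant $M$. Also,
\[
\e_N^{-1}A_N(t)\to\Big(I+\frac{\lambda^2}2\,\cC\Big)^{-1/2}e^{t\Delta}\Xi
\]
in probability in $C^k([t_0,1]\times\T^4)$, for every $k\ge0$ and $t_0\in(0,1)$.
\item If $\lambda>\lambda_c$, then $S_N\to\infty$ in probability.
\item There are finite constants $\lambda_b$ and $C$, depending only on $\g$, such that $\p(T_N^*\le CN^{-2})\to1$ whenever $\lambda>\lambda_b$.
\end{enumerate}
\end{theorem}

For $G=\mathrm{SU}(n)$ the factor in (a) is $(1+n\lambda^2)^{-1/2}$. A factor of the same form appears in \cite{GRZ,CD}, but the Allen--Cahn equation has no transition in $\lambda$ \cite{CD}.

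\begin{remark}
The singularities we construct come from the gauge. On flat connections \eqref{ZDDS} reduces to the harmonic map heat flow into $G$, which can blow up, as Oh and Tataru point out in \cite{OT}. The 4D Yang--Mills flow without gauge fixing has no finite-time singularities \cite{Wa}. We make no claim about its gauge-invariant observables when $\lambda\ge\lambda_c$.
\end{remark}

\begin{remark}
We do not compute $R_c$, treat $\lambda=\lambda_c$, or decide whether one can take $\lambda_b=\lambda_c$. Theorem \ref{thm:main} is stated for Gaussian fields and in the critical norm. It does not contain the non-Gaussian cases of \cite{CC,CM2}, or the stronger norms available for subcritical data.
\end{remark}

Here is the idea of the proofs. In place of a Picard expansion, we follow the derivative $W(t,x)$ of the solution with respect to a constant shift of the data. This matrix field plays the role of the corrector in stochastic homogenization (compare \cite{GO}). While $\sqrt tA$ and $W$ are under control, both are $O(g(t))$-Lipschitz functions of the noise. Gaussian concentration then keeps them near their means. The mean of $A$ vanishes by symmetry, and the mean of $W$ moves by $O(g(t)^2)$ per dyadic scale, which explains \ref{C}. Poincar\'e inequalities were used for related problems in \cite{CD,CM2}, and the symmetry was used in \cite{CM1,CM2}.

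For the 4D GFF we compute the drift of the mean of $W$. This resembles the one-loop calculations of L\"uscher and Weisz \cite{LW}, and it gives the factor in Theorem \ref{thm:gff}(a). The transition comes from rare regions. Among the $N^4$ cells of side $1/N$, one finds approximate rescaled copies of those shapes $a$ for which $\|\nabla a\|_2<4\sqrt2\pi\lambda$.

\subsection{Additional notation}

Constants $C,c>0$ may depend on $d$, $\dim\mathsf E$, $\kappa$ and upper bounds for the norms of $B$ and $P$. Subscripts show further dependence. Spatial integrals and the norms $\|\cdot\|_p$ are over $\R^d$ unless stated otherwise, and matrices carry the operator norm. Let $|f|_{t,x}$ be the root mean square of $|f|$ over the ball $\ball(x,\sqrt t)$, and set
\[
\|f\|_{(t)}=\sup_x|f|_{t,x},\qquad w_{t,x}(y)=e^{-|y-x|/\sqrt t},\qquad w=w_{1,0}.
\]
The norm $\|f\|_{(t)}$ is comparable to $t^{-d/4}\sup_x\|w_{t,x}f\|_2$. We also put
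\[
[h]_t=\|h\|_{(t)}+\sup_{0<|y|\le\sqrt t}(t/|y|^2)^\kappa\|h(\cdot+y)-h\|_{(t)},\qquad h_s=e^{s\Delta}h.
\]
Writing $h_s$ as an average of translates of $h$ gives, for $s\le t$,
\begin{equation}\label{heat}
\|h_s\|_{(t)}\le[h]_t,\quad\|h_s\|_\infty\le C[h]_s,\quad\|h_s-h\|_{(t)}+\sqrt s\,\|\nabla h_s\|_{(t)}\le C(s/t)^\kappa[h]_t.
\end{equation}

\subsection{Organization of the paper}
Section \ref{sec:det} states the deterministic results, which are proved in Appendix \ref{app:pde}. Section \ref{sec:outline} states the probabilistic estimates and deduces the three theorems. Those estimates are proved in Section \ref{sec:tech}. Appendix \ref{app:var} checks \ref{B} for our examples.

\section{Deterministic results}\label{sec:det}

We use two classical facts. The first is the local theory, which follows by contraction in the norm $\sup_t(\|A\|_\infty+\sqrt t\|\nabla A\|_\infty)$. Smooth data on $\R^d$ with bounded derivatives of all orders give a unique maximal solution of \eqref{NLH} in that class. It depends smoothly on the data, and Schwartz data give solutions in every $H^k$. If $\|A(0)\|_\infty\le\Lambda$, then $\|A(t)\|_\infty\le2\Lambda$ for $t\le c\Lambda^{-2}$. Hence $\|A(t)\|_\infty\to\infty$ at a finite lifespan. Solutions are also \emph{stable}: if $|A|\le\Lambda$ on $[0,T]$ and the data are changed by $\eta\le c_{\Lambda,T}$ in $L^\infty$, the new solution exists on $[0,T]$ and stays within $C_{\Lambda,T}\eta$ of $A$.

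The second fact is interior regularity \cite{Li}. Define the linearized operator
\[
\cL V=\partial_tV-\Delta V-\cN'(A)V,\qquad\cN'(A)V=B(V,\nabla A)+B(A,\nabla V)+3P(A,A,V).
\]
Suppose that $\sqrt r\|A(r)\|_\infty\le3M$ on $[s/2,s]$. If $V=A$ or $\cL V=0$, the interior $W^{2,1}_p$ estimates for the heat operator, iterated, give
\begin{equation}\label{int}
s^{k/2}|\nabla^kV(s,x)|\le C_{M,k}\Big(\frac1s\int_{s/2}^s|V(r)|_{s,x}^2\,dr\Big)^{1/2}.
\end{equation}
If $\cL V=f$, then \eqref{int} holds for $k\le1$ with $C_Ms\sup_{[s/2,s]}\|f\|_\infty$ added on the right.

The next lemma bounds the growth of perturbations by a small power of the ratio of times. From now on, $\delta=\kappa/4$.

\begin{lemma}\label{lem:prop}
For each $M\ge1$ there is $L=L(M)\ge2$ with the following property. Let $0<r<s\le t$. On $[r,s]$, suppose either that $\cL V=0$ and $\alpha=|A|$, or that $V=A-\tilde A$ is a difference of solutions and $\alpha=|A|+|\tilde A|$. Set $\alpha=0$ before time $r$. If
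\[
\sup_y\int_{u/L}^u\|\alpha(v)\|^2_{L^\infty(\ball(y,\sqrt u))}\,dv\le16M^2\quad\text{for all }u\in[r,s],
\]
then $\|w_{t,x}V(s)\|_2\le C_M(s/r)^\delta\|w_{t,x}V(r)\|_2$ for all $x$. Hence $\|V(s)\|_{(t)}\le C_M(s/r)^\delta\|V(r)\|_{(t)}$.
\end{lemma}

\begin{definition}
Let $W$ be the matrix solution of $\cL W=0$ with $W(0)=I$. Given $M\ge1$ and $K\ge2$, put $L=L(M)$ and
\[
Q_t=\sup_{0<s\le t}\max\bigg\{\frac{\sqrt s\|A(s)\|_\infty}M,\ \frac1M\sup_y\Big(\int_{s/L}^s\|A(r)\|^2_{L^\infty(\ball(y,\sqrt s))}dr\Big)^{1/2},\ \frac{\|W(s)\|_\infty}K\bigg\}.
\]
Set $Q_t=\infty$ if the lifespan is at most $t$. As a map into $[0,\infty]$, $t\mapsto Q_t$ is continuous and nondecreasing, and $Q_{0+}=1/K$.
\end{definition}

We write $D_h$ for the derivative with respect to the initial data in the direction $h$.

\begin{lemma}\label{lem:var}
If $Q_s\le3$ and $s\le t$, then
\begin{gather}
\|D_hA(s)-W(s)h_s\|_{(t)}\le C_MK(s/t)^\kappa[h]_t,\label{var1}\\
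\|D_hW(s)\|_{(t)}\le C_MK^2\sqrt s\,[h]_t,\label{var2}\\
\sqrt s\|D_hA(s)\|_\infty+\|D_hW(s)\|_\infty+\sqrt s\|\nabla D_hW(s)\|_\infty\le C_MK^2\sqrt s\,[h]_s.\label{var3}
\end{gather}
\end{lemma}

The remaining two results are specific to \eqref{ZDDS}.

\begin{prop}\label{prop:scatter}
Let $d=4$. Then $R_c>0$. For each $R<R_c$ there is $M_0$ such that Schwartz data with $\|\nabla a(0)\|_2\le R$ give global solutions satisfying
\[
\sup_{t>0}\sqrt t\|a(t)\|_\infty\le M_0,\qquad\int_0^\infty\|a(t)\|_\infty^2\,dt\le M_0^2.
\]
\end{prop}

Let $\mathcal X$ be the completion of $C_c^\infty(\R^d,\g^d)$ in the norm $\|f\|_*=\sup_ye^{-|y|/4}\sum_{k\le2}|\nabla^kf(y)|$.

\begin{prop}\label{prop:blow}
Let $\g$ be nonabelian. There is a nonempty open set $\mathcal O\subseteq\mathcal X$ such that no smooth periodic solution of \eqref{ZDDS} on $[0,1]\times\R^d$, of any period, has its initial data in $\mathcal O$.
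\end{prop}

\section{Outline of intermediate results and proofs of the main theorems}\label{sec:outline}

\subsection{Estimates at regular times}\label{sec:reg}

In this subsection the initial condition $X$ is a random trigonometric polynomial of bounded degree satisfying \ref{A}. Thus $X$ is a standard Gaussian vector in its finite-dimensional Cameron--Martin space $H$. We write $|Df|$ for the norm of the gradient of a function on $H$. We assume that
\begin{equation}\label{CM}
[h]_t\le g(t)\,t^{-1/2}\|h\|_H,\qquad h\in H,\ t\le1,
\end{equation}
with $g$ nondecreasing. Truncation does not increase variances, and $|(h,\phi)|\le\|h\|_H(\E(X,\phi)^2)^{1/2}$. So \ref{B} implies \eqref{CM} for every $X_N$, after multiplying $g$ by a constant. Constants may now also depend on $M$, $K$ and an upper bound for $g(1)$. They never depend on $\dim H$.

\begin{definition}
A time $t\in(0,1]$ is \emph{regular} if $\p(Q_t\le1)\ge1/2$. Put
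\[
\Omega_t=\{Q_t<3\}\subseteq H,\qquad\chi_t=\min\{1,(3-Q_t)_+\},\qquad Z(t)=\E[\chi_tW(t,0)].
\]
Let $X'$ be an independent copy of $X$, and let $X_\vartheta=X\cos\vartheta+X'\sin\vartheta$. For Borel $U\subseteq H$, define
\[
\capa(U)=\p\big(X_\vartheta\in U\text{ for some }\vartheta\in[0,\pi/2]\big)\ge\p(X\in U).
\]
\end{definition}

We write $\|f\|_{L^p(\Omega_t)}=(\E[1_{\Omega_t}|f|^p])^{1/p}$. By continuity of $Q$, the regular times form an interval $(0,t_*]$, and
\begin{equation}\label{boot}
\p(Q_{t_*}<1)>1/2\quad\text{implies}\quad t_*=1.
\end{equation}

\begin{lemma}\label{lem:mom}
Let $t$ be regular and write $g=g(t)$. The following hold for all $x$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\capa(\Omega_t^c)\le Ce^{-c/g^2}$.
\item The $L^4(\Omega_t)$ norms of $t^{(k+1)/2}\nabla^kA(t,x)$, $W(t,x)-Z(t)$ and $\sqrt t\,\nabla W(t,x)$ are at most $C_kg$.
\item $Z(0+)=I$, and $|Z(t)-Z(s)|\le Cg^2$ for $s\in[t/2,t]$.
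\item If $t\le u\le1$ and $|\phi|\le u^{-d/2}w_{u,x}$, then
\[
\Big\|\int\phi\,\big(A(t)-Z(t)e^{t\Delta}X\big)\Big\|_{L^2(\Omega_t)}\le C\frac{g(u)}{\sqrt u}\big((t/u)^\kappa+g\big)+\frac C{\sqrt t}e^{-c/g^2}.
\]
\end{enumerate}
\end{lemma}

The next lemma is a concentration inequality that needs a gradient bound only on a good set. It uses the rotation argument of Maurey and Pisier \cite{Pi}. The point is that the capacity of the bad set is not multiplied by $n$.

\begin{lemma}\label{lem:max}
Let $t$ be regular. Let $f_1,\dots,f_n$ be locally Lipschitz real functions on $\Omega_t$ with $\|f_i\|_{L^2(\Omega_t)}\le m$. Suppose that $|Df_i|\le\sigma$ a.e.\ on a Borel set $U\subseteq\Omega_t$. For $u>0$, the set $U'=U\cap\{\max_i|f_i|\le2m+2u\}$ satisfies
\[
\capa(H\setminus U')\le5\capa(H\setminus U)+10\,n\,e^{-u^2/(5\sigma^2)}.
\]
\end{lemma}

For $d=4$ and $X=\e_N\Xi_N$, Appendix \ref{app:var} gives \eqref{CM} with
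\begin{equation}\label{ggff}
\kappa=1/4,\qquad g(t)=C\e_N\min\{1,N\sqrt t\}.
\end{equation}

\begin{prop}\label{prop:loop}
Take the setting of Theorem \ref{thm:gff} with $\lambda<\infty$, and fix any $M$ and $K$. There are functions $b_N\ge0$, with $b_N(t)\to\lambda^2/4$ for each $t>0$, such that
\[
\sup_{t\le t_*}\big|Z(t)-(I+2b_N(t)\cC)^{-1/2}\big|\to0.
\]
For large $N$ and $t\le t_*$, we also have $\|A(t,x)-Z(t)e^{t\Delta}X(x)\|_{L^2(\Omega_t)}\le Cg(t)^{5/4}t^{-1/2}$.
\end{prop}

\subsection{Rare regions}

Call $a:\R^d\to\g^d$ a \emph{profile} if $\hat a\in C_c^\infty(\R^d\setminus\{0\})$. Put $I(a)=\int|\xi|^{d-2}|\hat a(\xi)|^2d\xi$, and fix $r_a$ such that $\hat a$ is supported in $\{|\xi|_\infty<r_a\}$. When $d=4$, we have $I(a)=\|\nabla a\|_2^2/(4\pi^2)$. By cutting off in frequency, any Schwartz function can be approximated by profiles in $C^2$ and $\dot H^1$ simultaneously. In particular, profiles are dense in $\mathcal X$.

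The data in Theorems \ref{thm:log} and \ref{thm:gff} both have the form
\begin{equation}\label{family}
X=\e_N(\log(2+N))^{\gamma/2}\,\Xi^\gamma_N,\qquad\e_N\text{ bounded},\quad\e_N\sqrt{\log N}\to\lambda.
\end{equation}

\begin{lemma}\label{lem:plant}
For the data \eqref{family}, we have $\E\|X\|_\infty\le C_\gamma\e_NN\sqrt{\log N}$ for $N\ge2$. If $a$ is a profile with $I(a)<2d\lambda^2$ and $\ell=r_a/N$, then
\[
\inf_{u\in\T^d}\|\ell X(u+\ell\,\cdot)-a\|_*\to0\quad\text{in probability.}
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: a uniform bound.} Let $X$ be as in Section \ref{sec:reg}, with $g$ satisfying \ref{C}. Take $M=1$ and $K=4$, and allow constants to depend on the function $g$. We claim that for every $q\ge1$,
\begin{equation}\label{apriori}
\p(Q_t>1/2)\le C_qt^q,\qquad t\le1.
\end{equation}
Put $f_{s,x}=\sqrt s|A(s,x)|+|W(s,x)-I|$. Fix $\eta>0$ so small that the bound $f\le\eta$ on $(0,t]\times\T^d$ implies $Q_t\le1/2$.

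Let $t\le t_0$ be regular, where $t_0$ is a small constant. On $\Omega_t$, the estimate \eqref{int} and the equations for $A$ and $W$ show that $f$ is $C$-Lipschitz in $(s/t,x/\sqrt t)$ for $s\in[t/2,t]$. So its supremum over $[t/2,t]\times\T^d$ is within $\eta/2$ of its maximum over a fixed set of $Ct^{-d/2}$ points. At each point, $|Df_{s,x}|\le Cg(t)$ on $\Omega_t$ by \eqref{var3} and \eqref{CM}. By Lemma \ref{lem:mom}(b),(c) and \ref{C},
\[
\|f_{s,x}\|_{L^2(\Omega_t)}\le Cg(t)+C\sum_{k\ge0}g(2^{-k}t)^2\le\eta/8.
\]
Lemmas \ref{lem:mom}(a) and \ref{lem:max} now give
\[
\p\Big(X\notin\Omega_t\ \text{ or }\sup_{[t/2,t]\times\T^d}f>\eta\Big)\le Ct^{-d/2}e^{-c/g(t)^2}\le C_qt^q.
\]
The last step uses $g(t)^2\log(1/t)\le2\int_t^{\sqrt t}g(s)^2ds/s\to0$. Summing over the times $2^{-k}t$ proves \eqref{apriori} for regular $t\le t_0$. Decrease $t_0$ so that $C_1t_0<1/2$. Then \eqref{boot} forces $t_*\ge t_0$, and \eqref{apriori} follows for all $t$.

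\emph{Step 2: differences.} We apply Step 1 to a larger system. For $N\le N'$ and $\Lambda\ge1$, the function $V=\Lambda(A_{N'}-A_N)$ solves
\[
\partial_tV=\Delta V+\Lambda\big(\cN(A_N+V/\Lambda)-\cN(A_N)\big).
\]
Hence $(A_N,V)$ solves an equation of the form \eqref{NLH} on $\mathsf E^2$, with coefficients bounded uniformly in $\Lambda$. Its initial condition $(X_N,\Lambda(X_{N'}-X_N))$ satisfies \ref{A} and has independent components.

Choose $\eta_j>0$ with $\int_0^1\min\{g^2,\eta_j\}\,dt/t\le2^{-j}$, and put $\tilde g^2=g^2+\sum_{j\ge1}\min\{g^2,\eta_j\}$. Then $\tilde g$ is nondecreasing, satisfies \ref{C}, and $\tilde g/g\to\infty$ at $0$.

Let $h$ be a unit vector in the Cameron--Martin space of $X_{N'}-X_N$. Since $h$ only has frequencies $|n|>N$, we can write $h=(1-e^{N^{-2}\Delta})h'$ with $h'$ of norm at most $2$ in that space. By \eqref{heat},
\[
\|h\|_{(t)}\le C\min\{1,(N^2t)^{-\kappa}\}g(t)t^{-1/2}.
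\]
Take the geometric mean of this bound and \eqref{CM}. This shows that the pair satisfies \eqref{CM} with $\kappa/2$ and $C\tilde g$, provided that $\Lambda=\Lambda_N$, where
\[
\Lambda_N^{-1}=\sup_{t\le1}\min\{1,(N^2t)^{-\kappa/2}\}\,g(t)/\tilde g(t)\to0.
\]
By Step 1, with probability at least $1-Ct$, both solutions exist on $[0,t]$ and
\begin{equation}\label{diff}
\sup_{s\le t}\sqrt s\|A_{N'}(s)-A_N(s)\|_\infty\le\Lambda_N^{-1}.
\end{equation}

\emph{Step 3: the limit.} Let $T_N$ be the unique $t$ with $t+\sup_{s\le t}\sqrt s\|A_N(s)\|_\infty=1$. By \eqref{apriori}, $\sup_N\E T_N^{-p}<\infty$ for every $p$. Put
\[
\Delta_{N,N'}=\sup_{s\le\max\{T_N,T_{N'}\}}\sqrt s\|A_{N'}(s)-A_N(s)\|_\infty,
\]
with value $\infty$ if either solution fails to exist that long. The definition of $T_N$ gives $|T_N-T_{N'}|\le\Delta_{N,N'}$.

On $[t,\max\{T_N,T_{N'}\}]$, one of the two solutions is bounded by $t^{-1/2}$. By stability, \eqref{diff} therefore implies $\Delta_{N,N'}\le C_t\Lambda_N^{-1}$ for large $N$. As $t$ is arbitrary, $\Delta_{N,N'}\to0$ in probability as $N,N'\to\infty$.

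Choose a subsequence with $\sum_j\Delta_{N_j,N_{j+1}}<\infty$ a.s. Let $T=\lim T_{N_j}$, and let $A=\lim A_{N_j}$ on $(0,T)$. Along the full sequence, $T_N\to T$ and $\sup_{s<\min\{T,T_N\}}\sqrt s\|A_N(s)-A(s)\|_\infty\to0$ in probability. By \eqref{int}, $s^{(k+1)/2}\|\nabla^kA_N(s)\|_\infty\le C_k$ for $s\le T_N$. Hence $A$ is a smooth solution, and interpolation gives convergence of all derivatives. Uniform integrability gives the moment statements.

Finally, apply Lemma \ref{lem:mom}(d) with $u=1$. We have $Z(t)\to I$ uniformly in $N$, and $t^{-1/2}e^{-c/g(t)^2}\to0$. Together with \eqref{heat} and \eqref{apriori}, this shows that $(A_N(t)-X_N,\phi)\to0$ in probability as $t\downarrow0$, uniformly in $N$. Letting $N\to\infty$ proves the last assertion.\qed

\subsection{Proof of Theorem \ref{thm:gff}(a)}

Fix $R$ with $4\sqrt2\pi\lambda<R<R_c$. Take $M_0$ from Proposition \ref{prop:scatter} and set $M=4(M_0+1)$. We choose $K$ in Step 1. Constants may depend on $\lambda$, but those written $C_M$ do not depend on $K$. Recall \eqref{ggff}, so that $\delta=1/16$. The main task is to show that
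\begin{equation}\label{goal}
\p(Q_{t_*}\le1/2)\to1.
\end{equation}

Let $\cT=\{2^{-k}t_*:k\ge0\}$. For $t\in\cT$, let $\cP_t\subset\T^4$ be a $\sqrt t$-dense grid with at most $Ct^{-2}$ points. Then $\|f\|_{(t)}\le C\max_{x\in\cP_t}|f|_{t,x}$ for periodic $f$. Call a family of sets $U_t\subseteq\Omega_t$ \emph{typical} if $\sum_{t\in\cT}\capa(U_t^c)\to0$ as $N\to\infty$. Since $\sum_{t\in\cT}g(t)^4\to0$, the family $(\Omega_t)$ is typical.

We have $g(t)^2\le C\min\{1,N^2t\}/\log N$. So there is $C_*$, depending only on $\lambda$, with
\[
\sum_{t\in\cT}t^{-2}e^{-C_*^2/(5g(t)^2)}\le\sum_{t\in\cT}t^{-2}N^{-5\max\{1,\,1/(N^2t)\}}\to0.
\]
Lemma \ref{lem:max} now yields the following rule.
\begin{enumerate}
\item[$(*)$] Let $(U_t)$ be typical and let $\Lambda>0$ be fixed. Suppose that $|Df_{t,x}|\le\Lambda g(t)$ on $U_t$ and that $\sup_{t,x}\|f_{t,x}\|_{L^2(\Omega_t)}\to0$. Then the sets $U_t\cap\{\max_{x\in\cP_t}|f_{t,x}|\le3C_*\Lambda\}$ are typical.
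\end{enumerate}
Below, $\theta\in(0,1/4]$ is fixed as $N\to\infty$, and constants do not depend on $\theta$.

\emph{Step 1: the bound on $W$.} Apply $(*)$ to $f_{t,x}=|W(\theta t)-Z(\theta t)|_{t,x}$, using \eqref{var2} and Lemma \ref{lem:mom}(b). On a typical family we get
\begin{equation}\label{Wavg}
\|W(\theta t)-Z(\theta t)\|_{(t)}\le C_MK^2\theta^{1/2}.
\end{equation}
By Proposition \ref{prop:loop}, $|Z|\le1+o(1)$ on $(0,t_*]$. The choice $\theta=K^{-4}$ therefore gives $\|W(\theta t)\|_{(t)}\le C_M$. By Lemma \ref{lem:prop} and \eqref{int}, $\|W(r)\|_\infty\le C_MK^{1/4}$ for $r\in[t/2,t]$. Fix $K$ so large that this is at most $K/2$. This bounds the third term in $Q_{t_*}$.

\emph{Step 2: comparison with the linear flow.} Now let $\theta$ be arbitrary, and put $s=\theta t$ and $r=\theta^{1/2}t$. Consider
\[
f_{t,x}=\sqrt t\,|A(s)-Z(s)e^{s\Delta}X|_{t,x}.
\]
Its $L^2(\Omega_t)$ norm is at most $Cg(t)\theta^{-1/2}$, which tends to $0$. Where \eqref{Wavg} holds, \eqref{var1} and \eqref{heat} give, for $\|h\|_H=1$,
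\begin{align*}
t^{-1/2}|D_hf_{t,x}|&\le\|D_hA(s)-W(s)h_s\|_{(t)}+\|W(s)-Z(s)\|_\infty\|h_s-h_r\|_{(t)}\\
&\qquad+\|W(s)-Z(s)\|_{(t)}\|h_r\|_\infty\\
&\le Cg(t)t^{-1/2}\big(\theta^{1/4}+\theta^{1/8}+\theta^{1/2}\theta^{-1/4}\big).
\end{align*}
For $t\in\cT$ and $x\in\cP_t$, define the rescaled fields
\[
\bar A(v,y)=\sqrt t\,A(tv,x+\sqrt ty),\qquad Y_{t,x}[X](y)=\sqrt t\,(e^{\theta t\Delta}X)(x+\sqrt ty).
\]
By $(*)$, with probability tending to one, all pairs $(t,x)$ satisfy
\begin{equation}\label{lin}
\big\|w\big(\bar A(\theta)-Z(\theta t)Y_{t,x}[X]\big)\big\|_2\le C\theta^{1/8}.
\end{equation}

\emph{Step 3: large deviations of the linear flow.} Fix $\nu>4$ and $R',R''$ with $2\pi\lambda\sqrt{2\nu}<R''<R'<R$. We claim that, with probability tending to one, every pair $(t,x)$ admits a function $b\in C_c^\infty(\R^4,\g^4)$ with
\begin{equation}\label{LD}
\|\nabla b\|_2\le R',\qquad\|w(Y_{t,x}[X]-b)\|_2\le2\theta^{1/8}.
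\end{equation}

We use Borell's inequality \cite{Bo}: if a subset of $H$ has Gaussian measure at least $1/2$, then its $u$-neighborhood has measure at least $1-e^{-u^2/2}$. We have $\E\|wY_{t,x}[X]\|_2^2\le Cg(t)^2/\theta\to0$. So for a given pair, outside an event of probability $N^{-\nu}$, there is $h\in H$ with
\[
\|h\|_H\le\sqrt{2\nu\log N},\qquad\|wY_{t,x}[X-h]\|_2\le\theta^{1/8}.
\]
The function $b_0=Y_{t,x}[h]$ has period $t^{-1/2}$ and mean zero. On one period cell and for large $N$,
\[
\|\nabla b_0\|_{L^2}\le\|\nabla h\|_{L^2(\T^4)}=2\pi\e_N\|h\|_H\le R'',\qquad\|b_0\|_{L^4}\le CR''.
\]
Choose a logarithmic cutoff $\zeta\in C_c^\infty(\R^4,[0,1])$ that equals $1$ on a large enough ball and has $\|\nabla\zeta\|_4$ small enough. Then $b=\zeta b_0$ satisfies \eqref{LD} whenever the support of $\zeta$ fits in a period cell. This holds for $t\le t_1$, with $t_1$ independent of $N$.

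There are $O(N^4\log^2N)$ pairs with $N^{-2}/\log N\le t\le t_1$, so a union bound covers them. For the other pairs we take $b=0$. Indeed, only boundedly many have $t>t_1$. For those with $t<N^{-2}/\log N$, we have $\|Y_{t,x}[X]\|_\infty\le\|X\|_\infty/(N\sqrt{\log N})$, which tends to $0$ in probability by Lemma \ref{lem:plant}.

\emph{Step 4: the bounds on $A$.} Work on the intersection of $\{X\in\Omega_{t_*}\}$ with the events above, and fix a pair $(t,x)$. Let $a$ solve \eqref{ZDDS} on $\R^4$ from time $\theta$, with $a(\theta)=Z(\theta t)b$. For large $N$ we have $\|\nabla a(\theta)\|_2\le R$, so
\[
\|a(v)\|_\infty\le M_0(v-\theta)^{-1/2},\qquad\int_\theta^\infty\|a(v)\|_\infty^2\,dv\le M_0^2.
\]
Since $3M+M_0\le4M$, Lemma \ref{lem:prop} applies to $\bar A-a$. With \eqref{lin} and \eqref{LD}, it gives
\[
\|w(\bar A(v)-a(v))\|_2\le C\theta^{-1/16}\theta^{1/8},\qquad v\in[\theta,1].
\]
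If $\theta\le1/(4L)$, then \eqref{int} bounds $\nabla\bar A$ and $\nabla a$ on $[1/(2L),1]$, uniformly in $\theta$. So we can fix $\theta$ small enough that $|\bar A-a|\le1$ on $[1/(2L),1]\times\ball(0,2)$. For $v\in[1/2,1]$ and $|y|\le1$, it follows that
\[
\sqrt v\,|\bar A(v,y)|\le2M_0+1,\qquad\Big(\int_{v/L}^v\|\bar A\|^2_{L^\infty(\ball(y,\sqrt v))}\Big)^{1/2}\le M_0+1.
\]
Both bounds are at most $M/2$, and both quantities are scale invariant. The regions $[t/2,t]\times\ball(x,\sqrt t)$ cover $(0,t_*]\times\T^4$. Together with Step 1, this proves \eqref{goal}.

\emph{Step 5: conclusion.} By \eqref{boot}, $t_*=1$ for large $N$, and hence $\p(S_N\le M)\to1$. Proposition \ref{prop:loop} gives the stated convergence in $L^2(\Omega_1)$ at each point $(t,x)$. By Lemma \ref{lem:mom}(b), \eqref{int} and the equation, every space-time derivative of $\e_N^{-1}A_N$ is bounded in $L^2(\Omega_1)$, uniformly on $[t_0,1]\times\T^4$. Dominated convergence, interpolation and the Sobolev embedding finish the proof.\qed

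\subsection{Proofs of Theorem \ref{thm:log} and Theorem \ref{thm:gff}(b),(c)}

\emph{Blow-up.} Choose a profile $a$ in the set $\mathcal O$ of Proposition \ref{prop:blow}, and define $\lambda_b$ by $I(a)=2d\lambda_b^2$. Suppose that $\lambda>\lambda_b$ in \eqref{family}. By Lemma \ref{lem:plant}, with probability tending to one, $\ell X(u+\ell\,\cdot)\in\mathcal O$ for some $u$. By scaling, $T_N^*\le\ell^2=r_a^2N^{-2}$ on this event.

This proves Theorem \ref{thm:gff}(c). It also proves Theorem \ref{thm:log} for $\gamma<1$, where $\lambda=\infty$. The proof of Theorem \ref{thm:gff}(a) did not assume that $\lambda_c$ is finite, so comparing (a) with (c) gives $\lambda_c\le\lambda_b<\infty$. Proposition \ref{prop:scatter} gives $\lambda_c>0$.

\emph{A lower bound.} Let $0<\lambda<\infty$. Let $a(t)$ be the solution started from a profile $a$ with $I(a)<2d\lambda^2$. Take $t_0$ in its lifespan and $\Lambda<\sqrt{t_0}\|a(t_0)\|_\infty$. We claim that
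\begin{equation}\label{lower}
\p\Big(T_N^*>t_0\ell^2\ \text{ and }\sup_{t\le t_0\ell^2}\sqrt t\|A_N(t)\|_\infty\le\Lambda\Big)\to0.
\end{equation}
Let $\bar A$ be the rescaling of $A_N$ by $\ell$ around a point $u$ given by Lemma \ref{lem:plant}. That lemma also shows that $\|\bar A(0)\|_\infty$ is tight. On the event in \eqref{lower}, the local theory then bounds $\bar A$ on $[0,t_0]$ by a tight random variable. The energy inequality \eqref{energy} with $\zeta=w$ shows that $\|w(\bar A(t_0)-a(t_0))\|_2\to0$ in probability on this event. But on the same event this norm is at least $\|w(|a(t_0)|-\Lambda t_0^{-1/2})_+\|_2>0$. This proves \eqref{lower}.

Now let $d=4$ and $\lambda_c<\lambda<\infty$, and fix any $\Lambda$. By the definition of $R_c$, some Schwartz data with $\|\nabla a\|_2<4\sqrt2\pi\lambda$, that is, with $I(a)<8\lambda^2$, satisfy $\sqrt{t_0}\|a(t_0)\|_\infty>\Lambda$ for some $t_0$. By stability we may take $a$ to be a profile. Then \eqref{lower} proves Theorem \ref{thm:gff}(b). The case $\lambda=\infty$ follows from (c).

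It remains to prove Theorem \ref{thm:log} for $\gamma\ge1$. If $\gamma>1$, Theorem \ref{thm:main} applies by Appendix \ref{app:var}. If $\gamma=1$, then $\lambda=\mu$, and \eqref{lower} holds for a small nonzero profile and some $\Lambda>0$. Suppose that the conclusion of Theorem \ref{thm:main} held. Each $\sqrt t\|A_N(t)\|_\infty$ vanishes as $t\downarrow0$, so $\sqrt t\|A(t)\|_\infty$ would vanish as well, by uniform convergence. Then $\sup_{t\le t_0\ell^2}\sqrt t\|A_N(t)\|_\infty\to0$ in probability, which contradicts \eqref{lower}.\qed

\section{Technical proofs}\label{sec:tech}

\subsection{Concentration}

We repeatedly use that $X_\vartheta$ and $\dot X_\vartheta=\partial_\vartheta X_\vartheta$ are independent copies of $X$ for each $\vartheta$. By the theorems of Rademacher and Fubini, the chain rule for a locally Lipschitz function holds along the path for a.e.\ $\vartheta$, almost surely.

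\begin{proof}[Proof of Lemma \ref{lem:mom}]
(a) The function $\min\{Q_t,3\}$ is continuous on $H$, because $Q$ exceeds $3$ before any blow-up. On the open set $\Omega_t$, the function $Q_t$ is a supremum of seminorms of $A$ and $W$. Those involving $A$ are bounded by $C\sup_{s\le t}\sqrt s\|A(s)\|_\infty$. So \eqref{var3} and \eqref{CM} show that $\min\{Q_t,3\}$ is $Cg$-Lipschitz on $H$. Its median is at most $1$, and Borell's inequality gives
\begin{equation}\label{tail}
\p(Q_t>2)\le e^{-c/g^2}.
\end{equation}
Also $|D\chi_t|\le Cg1_{\{2<Q_t<3\}}$ a.e. If a path starts in $\{Q_t\le2\}$ and leaves $\Omega_t$, then $\chi_t$ varies by at least $1$ along it. Hence $\capa(\Omega_t^c)\le\p(Q_t>2)+\frac\pi2\E|D\chi_t|$, which proves (a).

(b) Apply the Gaussian inequality $\|F-\E F\|_{L^p}\le C_p\||DF|\|_{L^p}$ of \cite{Pi} to $F=\chi_tf$. By \eqref{tail} and H\"older's inequality, for $p\in\{2,4\}$,
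\begin{equation}\label{poinc}
\|f-\E[\chi_tf]\|_{L^p(\Omega_t)}\le C\|Df\|_{L^p(\Omega_t)}+Ce^{-c/g^2}\|f\|_{L^8(\Omega_t)}.
\end{equation}
Translations and the map $X\mapsto-X(-\,\cdot)$ preserve both $Q_t$ and the law of $X$. The latter map sends $A(s,x)$ to $-A(s,-x)$. Therefore, for $s\le t$,
\begin{equation}\label{sym}
\E[\chi_tA(s,x)]=\E[\chi_tX(x)]=0,\qquad\E[\chi_tW(s,x)]\text{ does not depend on }x.
\end{equation}
Now \eqref{poinc} and \eqref{var3} give the bounds for $A$, $W$ and $\nabla W$. The bounds for $\nabla^kA$ follow from \eqref{int}.

(c) Bounded convergence gives $Z(0+)=I$. By \eqref{tail}, replacing $\chi_s$ by $\chi_t$ in $Z(s)$ costs at most $Ce^{-c/g^2}$. Put $\tilde B(v,\nabla A)=\sum_j(B_j(v,\partial_jA)-B_j(\partial_jA,v))$. We integrate the equation for $W$, and use stationarity to integrate by parts. Since $\E[\chi_t\nabla A]=0$, this gives
\begin{equation}\label{drift}
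Z(t)-Z(s)=\int_s^t\E\Big[\chi_t\big(\tilde B(W-Z,\nabla A)+3P(A,A,W)\big)(r,0)\Big]dr+O(e^{-c/g^2}).
\end{equation}
By (b), the integrand is $O(g^2/t)$.

(d) Let $f$ be the integral in the statement. Then $\E[\chi_tf]=0$ by \eqref{sym}, and $\|f\|_{L^8(\Omega_t)}\le Ct^{-1/2}$. By \eqref{var1} and the Cauchy--Schwarz inequality,
\[
|D_hf|\le\int|\phi||D_hA-Wh_t|+\int|\phi||W-Z||h_t|\le C[h]_u\Big((t/u)^\kappa+\Big(\int|\phi||W-Z|^2\Big)^{1/2}\Big).
\]
The claim follows from \eqref{poinc}, \eqref{CM} and (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
Let $V_i=\int_0^{\pi/2}1_U(X_\vartheta)|Df_i(X_\vartheta)\cdot\dot X_\vartheta|\,d\vartheta$. By Jensen's inequality, $\E e^{\beta V_i}\le2e^{\pi^2\beta^2\sigma^2/8}$ for $\beta>0$. Hence $\p(V_i>u)\le2e^{-u^2/(5\sigma^2)}$. Let $\mathcal E$ be the event that the path leaves $U$ or that some $V_i>u$. Then
\[
\p(\mathcal E)\le\capa(H\setminus U)+2ne^{-u^2/(5\sigma^2)}.
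\]
Outside $\mathcal E$, each $f_i$ oscillates by at most $u$ along the path.

Let $\mathcal F$ be the event that $X\in\Omega_t$ and $|f_i(X)|>2m+u$ for some $i$. Condition on such an $X$, and fix such an $i$. By regularity and Chebyshev's inequality, with probability at least $1/4$ we have $X'\in\Omega_t$ and $|f_i(X')|\le2m$. This forces $\mathcal E$, so $\p(\mathcal F)\le4\p(\mathcal E)$. Outside $\mathcal E\cup\mathcal F$, the whole path lies in $U'$.
\end{proof}

\subsection{The renormalization factor}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
Let $t$ be regular and $N$ large, so that $g=g(t)\le1/2$. Put $s=gt$ and $\Phi(t)=e^{t\Delta}X$. Error terms for random fields are measured in $L^2(\Omega_t)$, uniformly in $x$. By Lemma \ref{lem:mom}(c), $Z$ varies by $O(g^2\log(1/g))$ on $[s,t]$.

By Lemma \ref{lem:mom}(b), $\cN(A(r))=O(g^2r^{-3/2})$ for $r\le t$. Duhamel's formula gives
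\begin{equation}\label{duh}
\nabla^k\big(A(t)-e^{(t-r)\Delta}A(r)\big)=O(g^2t^{-k/2}r^{-1/2}),\qquad k=0,1,\quad r\le t.
\end{equation}
Take $r=s$, and apply Lemma \ref{lem:mom}(d) at time $s$, with $u=t$, to the kernel of $\nabla^ke^{(t-s)\Delta}$. We get
\begin{equation}\label{Aexp}
\nabla^kA(t)=Z(t)\nabla^k\Phi(t)+O(g^{5/4}t^{-(k+1)/2}),\qquad k=0,1.
\end{equation}
This contains the last assertion of the proposition.

Next, write
\[
W(t)=e^{(t-s)\Delta}W(s)+\int_s^te^{(t-r)\Delta}\cN'(A(r))W(r)\,dr.
\]
By \eqref{poinc} at time $s$ and \eqref{var2}, the first term is $Z(s)+O(g^{3/2})$. By Lemma \ref{lem:mom}(b),
\[
\cN'(A(r))W(r)=B(Z(t),\nabla A(r))+O\big(g^2\log(1/g)\,r^{-1}\big).
\]
Using \eqref{duh} and then \eqref{Aexp}, we obtain
\begin{equation}\label{Wexp}
W(t)-Z(t)=t\,B\big(Z(t),Z(t)\nabla\Phi(t)\big)+O(g^{5/4}).
\end{equation}

Equation \eqref{ZDDS} decouples along the center and the simple ideals of $\g$. On the center, $W=I$. By symmetry, $Z(t)$ commutes with signed permutations of the coordinates and with inner automorphisms of $\g$. The adjoint representation of a compact simple Lie algebra is absolutely irreducible. So on each summand $Z(t)$ is a real scalar $z(t)$, and $\cC$ is a scalar $c_0\ge0$. We fix one summand.

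The components of $\Phi(r,0)$ are uncorrelated, with variance
\[
m(r)=\e_N^2\sum_{0<|n|_\infty\le N}|n|^{-2}e^{-8\pi^2|n|^2r}.
\]
The components of $\nabla\Phi(r,0)$ are uncorrelated, with variance $-m'(r)/8$. For a constant vector $v$, with repeated indices summed,
\[
3\,\E P(\Phi,\Phi,v)_i=\E\big([v_j,[\Phi_j,\Phi_i]]+[\Phi_j,[v_j,\Phi_i]]+[\Phi_j,[\Phi_j,v_i]]\big)=(0+1-4)\,m\,\cC v_i.
\]
For the quadratic term,
\[
\tilde B(B(v,\nabla\Phi),\nabla\Phi)_i=2\big[[v_k,2\partial_k\Phi_j-\partial_j\Phi_k],\ \partial_j\Phi_i-\partial_i\Phi_j+\delta_{ij}\dv\Phi\big].
\]
Summed over $j$, the covariance of the two Gaussian factors is diagonal in the Lie algebra index and equals
\[
\big(2(1-4+1)-(4-1+1)\big)(-m'/8)\,\delta_{ik}=m'\delta_{ik}.
\]
Since $\sum_a[[v_i,S^a],S^a]=-\cC v_i$, the quadratic term has mean $-2m'\cC v_i$.

Insert \eqref{Aexp} and \eqref{Wexp} into \eqref{drift}, remove $\chi_t$ by \eqref{tail}, and sum over dyadic intervals. With $\beta(r)=3m(r)+2rm'(r)$, we find
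\[
z(t)=1-c_0\int_0^t\beta(r)z(r)^3\,dr+O\Big(\sum_{k\ge0}g(2^{-k}t)^{9/4}\Big).
\]
The error is $O(\e_N^{9/4}\log N)$, which tends to $0$. Put
\[
b_N(t)=\int_0^t\beta=\int_0^tm+2tm(t)\ge0.
\]
The function $(1+2c_0b_N)^{-1/2}$ solves the same integral equation with no error. We have $|z|\le3K$ and $\int_0^1|\beta|\le C\int_0^1g(r)^2dr/r\le C$. Gr\"onwall's inequality gives the uniform convergence. Finally, for fixed $t>0$,
\[
b_N(t)=\frac{\e_N^2}{8\pi^2}\sum_{0<|n|_\infty\le N}|n|^{-4}+O_t(\e_N^2)=\frac{\e_N^2\log N}4+O_t(\e_N^2)\to\frac{\lambda^2}4.\qedhere
\]
\end{proof}

\subsection{Rare regions}

\begin{proof}[Proof of Lemma \ref{lem:plant}]
For $0<|n|_\infty\le N$, each component of $\hat X(n)$ has variance $\sigma_n^2|n|^{2-d}$, where
\[
\sigma_n^2=\e_N^2\big(\log(2+N)/\log(2+|n|)\big)^\gamma\le C_\gamma\e_N^2(1+N/|n|).
\]
Hence $\E|\nabla^kX(x)|^2\le C_{\gamma,k}\e_N^2N^{2k+2}$. By Bernstein's inequality, $\|X\|_\infty$ is at most twice the maximum of $|X|$ over a grid of $CN^d$ points. This proves the first claim.

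Put $Y^u=\ell X(u+\ell\,\cdot)$. The Sobolev embedding on unit cubes shows that $\E\|Y^u\|_*\le C\e_N$ and that $Y^u$ is tight in $\mathcal X$. Passing to subsequences, we may assume that $\e_N\to\e$.

Suppose first that $\e>0$. Then $Y^u$ converges in law to the stationary Gaussian field $Y$ with spectral density $\e^2|\xi|^{2-d}1_{\{|\xi|_\infty\le r_a\}}$. The covariance of $Y^u(y)$ and $Y^v(y')$, as a function of $u-v$, has squared $L^2(\T^d)$ norm at most $C\ell^4\sum_n\sigma_n^4|n|^{4-2d}\to0$. So for independent uniform points $U_1,\dots,U_k$, the fields $Y^{U_i}$ converge jointly to independent copies of $Y$. The profile $a$ lies in the Cameron--Martin space of $Y$, and hence in its support. Thus $q=\p(\|Y-a\|_*<\eta)>0$ for each $\eta>0$, and
\[
\liminf_N\p\big(\inf_u\|Y^u-a\|_*<\eta\big)\ge1-(1-q)^k.
\]
Now let $k\to\infty$.

Suppose next that $\e=0$. We show that adding a copy of $a$ at a random place barely changes the law of $X$. This is the truncated second moment method from signal detection \cite{IS}. Define $h^u\in H$ by $h^u(x)=\sum_{k\in\mathbb Z^d}\ell^{-1}a((x-u+k)/\ell)$. Then
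\[
\Gamma(v-u):=\langle h^u,h^v\rangle_H=\sum_n\sigma_n^{-2}|n|^{d-2}\ell^{2d-2}|\hat a(\ell n)|^2e_n(v-u).
\]
Only $|n|$ comparable to $N$ contribute, and there $\sigma_n/\e_N\to1$. Hence $\Gamma(0)=(I(a)+o(1))\e_N^{-2}$. For some $\nu>0$ and all large $N$, we therefore have
\[
\Gamma(0)\le2(d-2\nu)\log N,\qquad\int_{\T^d}\Gamma^2\le CN^{-d}\log^2N.
\]

The law of $X+h^u$ has density $L_u=\exp(\langle X,h^u\rangle_H-\Gamma(0)/2)$ with respect to the law of $X$. Put $\tilde L_u=\min\{L_u,N^{d-\nu}\}$. Under the shifted law, $\log L_u$ is Gaussian with mean $\Gamma(0)/2$ and variance $\Gamma(0)$. Hence $\E(L_u-\tilde L_u)\to0$. Moreover, $\E[\tilde L_u\tilde L_v]\le\min\{e^{\Gamma(v-u)},N^{d-\nu}\}$. So for every $\eta>0$,
\[
\E\Big(\int_{\T^d}\tilde L_u\,du\Big)^2\le e^\eta+N^{d-\nu}\eta^{-2}\int_{\T^d}\Gamma^2=e^\eta+o(1).
\]
It follows that $\int_{\T^d}L_u\,du\to1$ in $L^1$. Equivalently, if $U$ is uniform and independent of $X$, the total variation distance between $X$ and $X+h^U$ tends to $0$. The rescaling of $X+h^U$ around $U$ is $Y^U+\sum_ka(\cdot+k/\ell)$, which tends to $a$ in $\mathcal X$ in probability.
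\end{proof}

\appendix

\section{Variance bounds}\label{app:var}

Let $\phi$ be as in \ref{B}. Suppose that $X$ has independent components, whose Fourier coefficients have variances $\sigma_n^2|n|^{2-d}$ for $n\ne0$ and vanish for $n=0$. We have
\[
|\hat\phi(n)|^2\le Ct^{d/2},\qquad\sum_n|\hat\phi(n)|^2\le C,\qquad|e_n(y)-1|^2\le C|n||y|.
\]
Use the first bound for $|n|\le t^{-1/2}$ and the second for $|n|>t^{-1/2}$. Since $d\ge3$, we obtain \ref{B} with $\kappa=1/4$ whenever
\[
g(t)^2\ge Ct\sum_{0<|n|\le t^{-1/2}}\sigma_n^2|n|^{2-d}+C\sup_{|n|>t^{-1/2}}\sigma_n^2.
\]
This gives $g(t)^2=C(\log(2+1/t))^{-\gamma}$ for $\Xi^\gamma$, and \eqref{ggff} for $\e_N\Xi_N$.

Now suppose that \eqref{cov} holds, and take the same logarithmic $g$. By Young's inequality, the two variances in \ref{B} are bounded by the $L^1(\ball(0,2\sqrt t))$ norms of $\rho$ and of $2\rho-\rho(\cdot+y)-\rho(\cdot-y)$. The first is at most $Cg(t)^2t^{d/2-1}$. The second is at most
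\[
Cg(t)^2\Big(\int_{|x|\le3|y|}\frac{dx}{|x|^2}+|y|\int_{|y|\le|x|\le3\sqrt t}\frac{dx}{|x|^3}\Big)\le Cg(t)^2t^{d/2-1}(|y|/\sqrt t)^{1/2}.
\]
So \ref{B} holds with $\kappa=1/8$.

\section{Deterministic PDE proofs}\label{app:pde}

\begin{proof}[Proof of Lemma \ref{lem:prop}]
In both cases, $\partial_vV=\Delta V+B(V,\nabla A)+O(\alpha|\nabla V|+\alpha^2|V|)$. Test this equation against $\zeta^2V$ for a Lipschitz weight $\zeta$. Integrate by parts to move the derivative off $A$, and absorb $\nabla V$ by Young's inequality. This gives
\begin{equation}\label{energy}
\frac d{dv}\|\zeta V\|_2^2\le C\int(\zeta^2\alpha^2+|\nabla\zeta|^2)|V|^2.
\end{equation}
Fix $u\in[r,s]$ and put $u_0=\max\{r,u/L\}$. Choose functions $\phi_i$ with $\sum_i\phi_i^2=1$ and $|\nabla\phi_i|\le Cu^{-1/2}$, supported in balls of radius $\sqrt u$ with bounded overlap. Apply \eqref{energy} with $\zeta=\phi_iw_{t,x}$, use Gr\"onwall's inequality on the term containing $\alpha$, and sum over $i$. For $v\in[u_0,u]$ we get
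\[
\|w_{t,x}V(v)\|_2^2\le e^{CM^2}\Big(\|w_{t,x}V(u_0)\|_2^2+\frac Cu\int_{u_0}^v\|w_{t,x}V\|_2^2\Big).
\]
Hence $\|w_{t,x}V(u)\|_2\le C_0\|w_{t,x}V(u_0)\|_2$, where $C_0\ge2$ depends on $M$ but not on $L$. Choose $L=C_0^{1/\delta}$ and iterate over $u=s,s/L,s/L^2,\dots$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:var}]
Let $V=D_hA$, so that $\cL V=0$ and $V(0)=h$. By \eqref{int}, $\|\nabla W(r)\|_\infty\le C_MKr^{-1/2}$ for $r\le s$. The function $V-Wh_r$ vanishes at $r=0$, and
\[
\cL(V-Wh_r)=\sum_j\big(2\,\partial_jW\,\partial_jh_r+B_j(A,W\partial_jh_r)\big).
\]
By \eqref{heat}, the right side has $\|\cdot\|_{(t)}$ norm at most $C_MKr^{-1}(r/t)^\kappa[h]_t$. Duhamel's formula and Lemma \ref{lem:prop} give \eqref{var1}, because $\delta<\kappa$.

Combining \eqref{var1} with \eqref{int}, averaged over balls of radius $\sqrt t$, gives
\[
\|V(r)\|_{(t)}+\sqrt r\|\nabla V(r)\|_{(t)}\le C_MK[h]_t,\qquad r\le s.
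\]
Next, $D_hW$ vanishes at time $0$ and satisfies
\[
\cL D_hW=B(V,\nabla W)+B(W,\nabla V)+6P(A,V,W).
\]
The right side has $\|\cdot\|_{(t)}$ norm at most $C_MK^2r^{-1/2}[h]_t$. Duhamel's formula gives \eqref{var2}, because $\delta<1/2$. For \eqref{var3}, take $t=s$ and apply \eqref{int}, first to $V$ and then to $D_hW$.
\end{proof}

In the rest of the appendix the equation is \eqref{ZDDS}, and repeated indices are summed. Put
\[
\mathsf D_i=\partial_i+[A_i,\cdot\,],\quad F_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],\quad J_i=\mathsf D_jF_{ji},\quad\psi=\partial_jA_j.
\]
Then $\partial_tA_i=J_i+\mathsf D_i\psi$ and $\partial_tF_{ij}=\mathsf D_iJ_j-\mathsf D_jJ_i+[F_{ij},\psi]$. Integration by parts gives, for a weight $\zeta$,
\begin{align}
\frac d{dt}\|\zeta F\|_2^2&\le-2\|\zeta J\|_2^2+8\big\||\nabla\zeta|F\big\|_2^2,\label{enF}\\
\frac12\frac d{dt}\|\zeta A\|_2^2&\le\|\zeta A\|_2\|\zeta J\|_2+\big\||\nabla\zeta|A\big\|_2^2.\label{enA}
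\end{align}

\begin{proof}[Proof of Proposition \ref{prop:scatter}]
Let $y(t)=\sup_{s\le t}\big(s^{1/6}\|a(s)\|_6+s^{2/3}\|\nabla a(s)\|_6+s^{1/2}\|a(s)\|_\infty\big)$. Then $\|\cN(a(s))\|_3\le Cs^{-5/6}(y^2+y^3)$. The $L^p$--$L^q$ bounds for the heat semigroup give $y\le C\|a(0)\|_4+C(y^2+y^3)$. Since $\|a(0)\|_4\le C\|\nabla a(0)\|_2$, a continuity argument shows that $R_c>0$.

Now let $R<R_c$. Global existence and the first bound follow from the definition of $R_c$. By \eqref{enF} with $\zeta=1$, we have $\int_0^\infty\|J\|_2^2\,dt\le C(R^2+R^4)$. By \eqref{enA} with $\zeta=w_{t,x}$, followed by \eqref{int},
\[
\|a(t)\|_\infty\le C_R\Big(\|a(0)\|_{(t)}+\frac1t\int_0^t\|J(s)\|_2\,ds\Big).
\]
The second term is bounded in $L^2(dt)$ by Hardy's inequality. For the first, let $a^{(j)}$ be the Littlewood--Paley pieces of $a(0)$. Bernstein's inequality gives $\|a^{(j)}\|_{(t)}\le C\min\{4^j,t^{-1}\}\|a^{(j)}\|_2$. Therefore
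\[
\sqrt t\,\|a(0)\|_{(t)}\le C\sum_j\min\{2^j\sqrt t,(2^j\sqrt t)^{-1}\}\,2^j\|a^{(j)}\|_2.
\]
Schur's test yields $\int_0^\infty\|a(0)\|_{(t)}^2dt\le CR^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blow}]
We adapt the topological argument of Chen and Ding \cite{ChD} for harmonic maps. We must allow nonzero curvature, and we have no uniform pointwise bounds far from the origin.

Since $\g$ is compact and nonabelian, it contains a copy of $\mathfrak{su}(2)$. Let $U:\R^3\to\mathrm{SU}(2)$ be smooth, constant outside the unit ball, and of degree one. Put $\omega=U^{-1}dU$. Write $x=(x',x'')\in\R^3\times\R^{d-3}$, and let $a^r(x)=r^{-1}\omega(x'/r)$, with the last $d-3$ components equal to zero. This connection is flat.

We claim that $\mathcal O=\{f:\|f-a^r\|_*<r^3\}$ works for some small $r$. Suppose not. Then there is a sequence $r\to0$ and there are smooth periodic solutions $A$ on $[0,1]$ with $\|A(0)-a^r\|_*<r^3$. All limits below are along this sequence. The initial data satisfy
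\begin{equation}\label{init}
|F(0,x)|\le o(1)e^{|x|/2},\qquad\|wA(0)\|_2\to0,\qquad A(0)\to0\text{ in }C^2_{\rm loc}(\{x'\ne0\}).
\end{equation}
By \eqref{enF} and \eqref{enA},
\begin{equation}\label{small}
\sup_{t\le1}\big(\|wF\|_2+\|wA\|_2\big)+\int_0^1\|wJ\|_2^2\,dt\to0.
\end{equation}

\emph{Step 1: monotonicity.} Fix a center $z_0=(t_0,x_0)$ with $t_0>0$. Let $\tau=t_0-t$, and put
\[
p=(4\pi\tau)^{-d/2}e^{-|x-x_0|^2/(4\tau)},\qquad\xi=\frac{x-x_0}{2\tau},\qquad\tilde J_i=J_i-\xi_jF_{ji}.
\]
Define $\Theta_F=\tau^2\int|F|^2p$ and $\Theta_A=\tau\int|A|^2p$. Then
\begin{equation}\label{mono}
\frac{d\Theta_F}{dt}=-4\tau^2\int|\tilde J|^2p,\qquad\frac{d\Theta_A}{dt}=-2\tau\int|\psi-\xi_jA_j|^2p+2\tau\int\langle A_i,\tilde J_i\rangle p.
\end{equation}
The first identity is Hamilton's monotonicity formula \cite{Ha}; the gauge term does not affect $|F|^2$. The second is a version of Struwe's formula \cite{St}. To verify it, use $\partial_tp=-\Delta p$ and $\nabla p=-\xi p$, and add the identities
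\begin{align*}
\int\langle A_i,\partial_tA_i\rangle p&=\int\big(\langle A_i,J_i\rangle-|\psi|^2+\langle\psi,\xi_jA_j\rangle\big)p,\\
-\frac12\int|A|^2\Delta p&=-\int\xi_j\langle A_i,\partial_iA_j+F_{ji}\rangle p\\
&=\int\Big(\frac{|A|^2}{2\tau}+\langle\psi,\xi_jA_j\rangle-|\xi_jA_j|^2-\langle A_i,\xi_jF_{ji}\rangle\Big)p.
\end{align*}

We also use the usual choice of blow-up points. Suppose that a sequence of continuous functions $f\ge0$ is unbounded on a compact subset of a relatively open set $O\subseteq[0,1]\times\R^d$. Along a subsequence, there are then centers $z_0$ in a compact subset of $O$ such that $\Lambda=f(z_0)\to\infty$ and
\[
f\le2\Lambda\quad\text{on}\quad[\max\{0,t_0-\Lambda^{-2}\},t_0]\times\ball(x_0,\Lambda^{-1}).
\]
To find them, take points $z'$ in the compact set with $f(z')\to\infty$, and maximize $(\eta-\operatorname{dist}(z,z'))f(z)$. Here $\eta$ is small and fixed, and the distance is parabolic. We rescale this cylinder to unit radius.

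\emph{Step 2: $F$ is locally bounded on $[0,1]\times\R^d$.} This is the $\e$-regularity argument of \cite{CS}. By \eqref{init} and \eqref{mono}, $\Theta_F\to0$ uniformly in $\tau$ and locally uniformly in $z_0$. If the claim fails, choose blow-up points for $f=|F|^{1/2}$. By \eqref{init}, they have $t_0>0$.

After rescaling, $v=|F|^2$ equals $1$ at the center and is at most $16$ on the cylinder. The Bochner inequality $(\partial_t-\Delta)|F|^2\le C|F|^3$ gives $(\partial_t-\Delta)v\le Cv$ there. Since $\Theta_F\to0$, bounded convergence shows that $\iint v\to0$ over the cylinder. If the cylinder meets the initial time, the supremum $v_0$ of $v$ on its base tends to $0$ by \eqref{init}. Otherwise set $v_0=0$. The parabolic mean value inequality gives $1\le C\iint v+Cv_0$, a contradiction. (At the initial time, apply it to $(e^{-Ct}v-v_0)_+$, extended by zero to $t<0$.)

\emph{Step 3: $A$ and $\nabla A$ tend to $0$ locally uniformly on}
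\[
O=([0,1]\times\R^d)\setminus\{t=0,\ x'=0\}.
\]
Let $z_0$ range over a compact subset of $O$. By Step 2 and \eqref{small}, $\Theta_F\le\min\{o(1),C\tau^2\}$. By \eqref{mono}, we have $\frac d{dt}\Theta_A^{1/2}\le(\tau\int|\tilde J|^2p)^{1/2}$. Apply the Cauchy--Schwarz inequality on each dyadic range of $\tau$, and use the first identity in \eqref{mono}. This gives
\[
\sup_{t<t_0}\Theta_A^{1/2}\le\Theta_A^{1/2}\big|_{t=0}+\sum_{k\ge0}\Theta_F^{1/2}\big|_{\tau=2^{-k}t_0}\to0.
\]
The first term tends to $0$ by \eqref{init}, since either $t_0$ or $|x_0'|$ is bounded below.

Suppose that $A$ is not locally bounded on $O$, and choose blow-up points for $f=|A|$. After rescaling, $|A|$ equals $1$ at the center and is at most $2$ on the cylinder. Hence $|\partial_tA-\Delta A|\le C(|A|+|\nabla A|)$ there. The $L^2$ norm of $A$ on the cylinder tends to $0$, because $\Theta_A\to0$. If the cylinder meets the initial time, the data on its base tend to $0$ in $C^2$; we subtract them and extend by zero to $t<0$. The local $W^{2,1}_p$ estimate now shows that $A\to0$ at the center, a contradiction. So $A$ is locally bounded on $O$. The same local estimate, with \eqref{init} and \eqref{small}, proves the claim.

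\emph{Step 4: the contradiction.} Let $i,j,k$ range over $\{1,2,3\}$, and consider the Chern--Simons density
\[
\operatorname{cs}(A)=\epsilon_{ijk}\big(\langle A_i,\partial_jA_k\rangle+\tfrac13\langle A_i,[A_j,A_k]\rangle\big).
\]
Differentiating in time and using the Bianchi identity gives
\[
\partial_t\operatorname{cs}(A)=\epsilon_{ijk}\big(\langle J_i,F_{jk}\rangle+\partial_i\langle\psi,F_{jk}\rangle+\partial_j\langle A_i,J_k+\mathsf D_k\psi\rangle\big).
\]
Take a smooth compactly supported $\phi(x)=\phi_1(x')\phi_2(x'')$, with $\phi_1=1$ near $0$ and $\int\phi_2=1$. Integrate the last identity against $\phi$ over $[0,1]\times\R^d$.

The first term tends to $0$ by \eqref{small}. In the other two, move the outer derivative onto $\phi$. They are then supported in a compact subset of $O$. After one more integration by parts to remove the derivative from $\psi$, they tend to $0$ by Step 3 and \eqref{small}. Step 3 also gives $\int\phi\operatorname{cs}(A(1))\to0$. We conclude that $\int\phi\operatorname{cs}(A(0))\to0$.

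On the other hand, $\int\phi\operatorname{cs}(A(0))=\int_{\R^3}\operatorname{cs}(\omega)+O(r)$. Since $\omega$ is flat,
\[
\operatorname{cs}(\omega)=-\tfrac16\epsilon_{ijk}\langle\omega_i,[\omega_j,\omega_k]\rangle.
\]
This is the pullback under $U$ of a nonzero invariant volume form on $\mathrm{SU}(2)$. Its integral is nonzero because $U$ has degree one, which is a contradiction.
\end{proof}

\end{document}
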